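# Parallel transport for all numerically flat bundles on $p$-adic varieties

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be a connected smooth complete variety over $\overline{\mathbb Q}_p$. A vector bundle on $X_{\mathbb C_p}$ is *numerically flat* if its pullback to every smooth projective curve is semistable of degree $0$. For projective $X$ this means that it is semistable with vanishing rational Chern classes.

**Previous results.** Deninger and Werner [DW17] construct étale parallel transport for bundles having a model with numerically flat *reduction*. They ask for a criterion not involving models, and hope that numerical flatness suffices. Würthen [Wü] extended their construction to rigid varieties and proved full faithfulness. Mann and Werner [MW] require the model only after a proper cover. For curves of genus $\ge2$, Xu [Xu] showed that a bundle comes from a representation exactly when it has potentially strongly semistable reduction of degree $0$.

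Without a hypothesis on models, the result was known for line bundles and their extensions [DW05, DW17] and on abeloid varieties [HMW]. For curves it is the zero Higgs field case of a question of Faltings [Fa]. Xu and Zhu [XZ] treat nonzero nilpotent Higgs fields in rank two, for a suitable lifting of the curve. They record in December 2026 that Faltings' question is open in rank $\ge 2$, even for zero Higgs field. (I recall that a 2024 preprint of Andreatta announced a negative answer. I have not been able to consult it; such an answer would be incompatible with Theorem 1.)

We remove the hypothesis on models, in every rank and dimension.

**Theorem 1.** *For a vector bundle $E$ on $X_{\mathbb C_p}$ the following are equivalent.*

*(a) $E$ is numerically flat.*

*(b) $E\otimes\widehat{\mathcal O}$ is trivial on the universal pro-finite-étale cover of $X_{\mathbb C_p}$. Equivalently, it is the pro-étale bundle attached to a continuous $\mathbb C_p$-representation of $\pi_1(X)$.*

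*(c) There are a finite étale cover $Y\to X$ and a model $\mathcal Y$ of $Y$ over $\overline{\mathbb Z}_p$ such that $E|_Y$ extends to a vector bundle on $\mathcal Y\otimes\mathcal O_{\mathbb C_p}$ with trivial special fibre.*

**Corollary 2.** *Every numerically flat bundle has a canonical continuous parallel transport along étale paths, extending that of [DW17] and compatible with tensor operations, pullback and Galois conjugation. The category $\mathcal B^\sharp(X_{\mathbb C_p})$ of [DW17, §10] consists of all numerically flat bundles. It is equivalent to the category of representations of $\pi_1(X)$ with vanishing canonical Higgs field.*

In particular, every semistable bundle of degree $0$ on a curve has potentially strongly semistable reduction. We do not treat nonzero Higgs fields, or varieties not defined over $\overline{\mathbb Q}_p$.

**Method.** In §§3–4 we realize the Frobenius twists of a nearly flat lattice, approximately, on one fixed curve over a local field, and apply the pigeonhole principle. Such periodicity arguments go back to Lange–Stuhler, [DW05] and the Higgs–de Rham flow of Lan–Sheng–Zuo. The estimates in §3 sharpen those of Tate, Sen and Ax. In §5 we pass from $\overline{\mathbb Q}_p$ to $\mathbb C_p$ by the Uhlenbeck–Yau principle that degenerating metrics produce a destabilizing subbundle. In §6 we pass to higher dimension by an index bound in the spirit of Nori's weak Lefschetz theorem.

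## 2. Flat frames

Put $K=\mathbb C_p$, with valuation ring $\mathfrak o$, maximal ideal $\mathfrak m$ and $v(p)=1$. Points of analytic spaces are Berkovich points. For a matrix $M$ of functions, $v(M)$ is the infimum of the valuations of its entries at all points. Let $r$ be the rank of $E$ and $H_N=1+p^NM_r(\mathfrak o)$. For $Y$ connected, smooth and proper over $K$, let $\widetilde Y$ be its universal pro-finite-étale cover. We use the following facts.

* **(F1)** $\widehat{\mathcal O}$ is a v-sheaf [SW], and $H^0(Y,E\otimes\widehat{\mathcal O})=H^0(Y,E)$. By the primitive comparison theorem [Sc13, Thm. 5.1], $\widehat{\mathcal O}(\widetilde Y)=K$ and $\mathfrak m$ kills $H^1(\widetilde Y,\mathcal O^+/q)$ for $0\ne q\in\mathfrak m$.
* **(F2)** The universal pro-finite-étale cover of a smooth affinoid is affinoid perfectoid, and functions from finite levels are dense on it [SW, Lemma 10.1.6]. This gives the *maximum principle*: a function on a pro-finite-étale cover of the affinoid attains its supremum above the Shilov boundary.
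* **(F3)** Almost purity: if $B$ is finite étale over a perfectoid algebra $A$, then $B^\circ$ is almost finite étale over $A^\circ$. Tilting preserves finite étale covers [Sc12].
* **(F4)** Let $H\supset\mathbb Q_p$ be a complete valued field and $x\in\widehat{\overline H}$. If $v(\sigma x-x)\ge s$ for all $\sigma\in G_H$, then $v(x-y)\ge s-2$ for some $y\in H$ [Ax].
* **(F5)** A pro-étale vector bundle on a smooth rigid space has a canonical Higgs field, compatible with pullback. It vanishes if and only if the bundle comes from an ordinary vector bundle (Rodríguez Camargo; see [He, Thm. 4.8]).

A *flat frame* of $E$ is a basis $e$ of $E\otimes\widehat{\mathcal O}$ on $\widetilde Y$. By (F1) it is unique up to $GL_r(K)$. So deck transformations multiply it on the right by constant matrices, which form the compact *monodromy group*.

If $E$ has a flat frame, evaluation $H^0(\widetilde Y,E\otimes\widehat{\mathcal O})\to E_y$ at a point $\tilde y$ above $y\in Y(K)$ is bijective. Parallel transport along a path $\gamma$ is $\mathrm{ev}_{\gamma\tilde y}\circ\mathrm{ev}_{\tilde y}^{-1}$. It is continuous, has the compatibilities in Corollary 2, and agrees with that of [DW17]; see [Wü]. Thus Corollary 2 follows from Theorem 1, (F1) and (F5).

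The next two lemmas are essentially known [Wü, MW]. They hold over any complete algebraically closed extension of $K$.

**Lemma 2.1.** *Suppose $E$ has frames $f_i$ on a v-cover of $\widetilde Y$ with $v(f_i^{-1}f_j-1)\ge\epsilon\in\mathbb Q_{>0}$ on all overlaps. Then $E$ has a flat frame $e$ with $v(f_i^{-1}e-1)\ge\epsilon/2$.*

*Proof.* Put $q=p^{3\epsilon/4}$. The $f_i$ span an $\widehat{\mathcal O}^+$-lattice $E^+$ and give a basis $\bar f$ of $E^+/q$. Let $M_n=H^0(\widetilde Y,E^+/q^n)$. By (F1), $\mathfrak m$ kills the cokernel of $M_{n+1}\to M_n$. Since $\mathfrak m^2=\mathfrak m$, the maps $\mathfrak mM_{n+1}\to\mathfrak mM_n$ are surjective. Hence $p^{\epsilon/4}\bar f$ lifts to $E^+$. Divide the lift by $p^{\epsilon/4}$. ∎

**Lemma 2.2.** *(i) Having a flat frame is preserved by pullbacks, duals and extensions, and implies numerical flatness.*

*(ii) It descends along $Y'\to Y$ if this is a finite map of smooth proper curves or a birational morphism of smooth proper varieties.*

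*Proof.* (i) Pullbacks and duals are clear. For an extension of $E''$ by $E'$, apply Lemma 2.1 to the frames consisting of $p^{-N}e'$ and local lifts of $e''$, for $N\gg0$.

Let $M$ be a line bundle of negative degree on a curve $C$ and $\psi$ a section of $M$ on $\widetilde C$. Take $0\ne h\in H^0(C,M^{-n})$ with $n>0$. The function $\psi^nh$ is constant and has a zero, so $\psi=0$. Thus no pullback of $E$ or $E^\vee$ to a curve has a negative line bundle quotient.

(ii) By v-descent it suffices to show that a flat frame is constant on the geometric fibres of $\widetilde Y'\to\widetilde Y$. In the birational case $\widetilde Y'=Y'\times_Y\widetilde Y$, and these fibres are connected by chains of proper curves.

For curves we may assume $Y'/Y$ Galois. The group $\Pi'=\mathrm{Aut}(\widetilde Y'/Y)$ acts on $H^0(\widetilde Y',E\otimes\widehat{\mathcal O})$. The stabilizer of a point acts trivially, as one sees by evaluating there. These stabilizers topologically generate $\ker(\Pi'\to\pi_1(Y))$, which is transitive on the fibres. ∎

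**Lemma 2.3.** *There is an integer $c_r$ with the following property. Let $e$ be a flat frame with monodromy in $H_N$, where $N>c_r$. On every sufficiently fine formal model of $Y$, the bundle $E$ extends to a vector bundle whose reduction modulo $p^{N-c_r}$ is trivialized by $e$. If $Y$ is a curve of genus $\ge2$, the stable model works.*

*Proof.* Let $y\in Y^{\rm an}$, $H=\mathcal H(y)$ and $V=E\otimes H$. Give $V\otimes\widehat{\overline H}$ the Galois-invariant norm for which $e$ is orthonormal.

Then $V$ has a basis that is orthogonal up to a factor depending only on $r$. Indeed, suppose a hyperplane $V'$ has one. Take $t\in V\setminus V'$ and a vector $w\in V'\otimes\widehat{\overline H}$ nearest to $t$. Since $\|\sigma w-w\|\le\|t-w\|$, applying (F4) to the coordinates of $w$ gives $w_0\in V'$ with $\|t-w_0\|\le c\|t-w\|$. Adjoin $t-w_0$ to the basis.

Apply (F4) to the coordinates of $e$ in this basis and approximate. We obtain a frame $b$ of $E$ near $y$ with $v(e^{-1}b-1)>N-c_r$ above $y$, hence above a neighbourhood of $y$. Compactness and Raynaud's theory of formal models give the first claim.

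For a curve, take the model semistable. Its map $\phi$ to the stable model has $R\phi_*\mathcal O=\mathcal O$. So the trivialization lifts to a basis over the preimage of each affine open, and the bundle descends. ∎

This proves (b)⇒(c). Take $Y$ with monodromy in $H_N$ and start from a model over $\overline{\mathbb Z}_p$. The required admissible blow-up has an ideal containing a power of $p$, so it descends to $\overline{\mathbb Z}_p$. The bundle algebraizes by formal GAGA. The implication (c)⇒(a) follows from [DW17, §9]. **It remains to prove (a)⇒(b).**

**Lemma 2.4.** *Let $C/K$ be a smooth projective curve, $D\subset C^{\rm an}$ a closed unit disc with coordinate $z$, $A$ a continuously metrized line bundle, and $k>\deg A\geq 0$. There is $c$ such that, for all sections $\psi$ of $A$ on $\widetilde C$, all $a\in\mathfrak o$ and all $\varepsilon\le1$ in $|K^\times|$,*
$$\sup_{\widetilde C}|\psi|\le c\,\varepsilon^{-k}\sup_{|z-a|\le\varepsilon}|\psi| .$$

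*Proof.* Choose an affine open $C^0\supset D$. For $n\gg0$ the bundle $A^{-n}(nk\Delta)$ on $C\times C^0$ has finitely many global generators $h_j$. View $h_j(\cdot,a)$ as rational sections of $A^{-n}$. By compactness, uniformly in $a$, we have $\max_j|h_j|\ge c^{-1}$ everywhere, and $|h_j|\le c\varepsilon^{-nk}$ at the Gauss point of $|z-a|\le\varepsilon$. That point is the Shilov boundary of the affinoid $C^{\rm an}\setminus\{|z-a|<\varepsilon\}$. Apply (F2) to $\psi^nh_j$ on this affinoid. ∎

**Ultralimits.** Given an ultrafilter, let $\mathfrak O$ be the ultrapower of $\mathfrak o$. Both $\mathfrak O$ and $\mathfrak O[1/p]$ are valuation rings. The residue field of $\mathfrak O[1/p]$ consists of bounded families modulo null families. Its completion $K^*$ is an algebraically closed valued extension of $K$, in which bounded families have limits.

## 3. Local estimates

Let $L$ be the completion of $\mathbb Q_p(x)$ for a Gauss valuation with $v(x)\in\mathbb Q$. Fix compatible primitive $p^n$-th roots of unity $\zeta_n$, and put
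$$Q_n=\mathbb Q_p(\zeta_n),\qquad L_n=L(\zeta_n,x^{1/p^n}),\qquad \mu_n=v(\zeta_n-1)\le 2p^{-n}.$$
The valuation of $L_n$ is again a Gauss valuation. It is discrete, and a uniformizer has valuation at least $c_0p^{-n}$ for some $c_0=c_0(L)>0$. The completion of $L_\infty=\bigcup L_n$ is perfectoid.

Let $\tau$ fix all $\zeta_n$ and multiply $x^{1/p^n}$ by $\zeta_n^{p^2}$. Let $\gamma$ fix all $x^{1/p^n}$ and send $\zeta_n$ to $\zeta_n^{1+p^2}$. Both have $p$-power order on $L_n$ and act trivially on its residue field. For $k\ge2$ put $\Sigma_k=\{\tau^{p^{k-2}},\gamma^{p^{k-2}}\}\subset\mathrm{Gal}(L_\infty/L_k)$. Let $P_n:L_\infty\to L_n$ be the normalized trace. It is $L_n$-linear and Galois equivariant.

**Lemma 3.1.** *Let $n\ge k\ge2$ and $f\in L_\infty$. Then $v(P_nf)\ge v(f)-\mu_n$. If $P_nf=0$, then $v(\sigma f-f)\le v(f)+2p^k\mu_n$ for some $\sigma\in\Sigma_k$.*

*Proof.* By density and $\mathbb Q_p(x)$-linearity, assume $f=\sum f_ax^a$ with $a\in\mathbb Z[1/p]$ and $f_a\in Q_\infty$. If $a$ has denominator $p^j$ with $j>n$, then $P_n$ kills $f_ax^a$, and $\tau^{p^{k-2}}-1$ raises its valuation by exactly $p^k\mu_j$. It therefore suffices to treat $f\in Q_\infty$ and $\sigma=\gamma^{p^{k-2}}$.

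The decomposition
$$Q_\infty=Q_n\oplus\bigoplus_{j>n,\ 0<b<p}\zeta_j^bQ_{j-1}$$
is $Q_n$-linear and $\sigma$-stable, and it also holds for the rings of integers. So its projections lower valuations by at most $\mu_n$.

For $g\in Q_{j-1}$, expanding in powers of $\zeta_{j-1}-1$ gives
$$v(\sigma g-g)\ge v(g)+(p^k-1)\mu_{j-1}>v(g)+p^k\mu_j.$$
Also $v(\sigma\zeta_j^b/\zeta_j^b-1)=p^k\mu_j$. Hence $\sigma-1$ raises valuations on $\zeta_j^bQ_{j-1}$ by exactly $p^k\mu_j$. Both claims follow. ∎

The next lemma is the key estimate. Its constants do not depend on the lattice.

**Lemma 3.2.** *Let $V$ be a finite-dimensional $L$-vector space. There are $c,n_0$, depending only on $L$ and $\dim V$, with the following property. For every $G_L$-stable lattice $\Lambda\subset V_{\overline L}$ and every $n\ge n_0$, the $\mathcal O_{\overline L}$-span of $\Lambda\cap V_{L_n}$ contains $p^{c/p^n}\Lambda$.*

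*Proof.* We induct on $\dim V$. Let $\nu$ be the valuation on $V_{\overline L}$ with unit ball $\Lambda$. Let $V'$ be a hyperplane and $e'$ a basis of the $\mathcal O_{L_n}$-lattice $\Lambda\cap V'_{L_n}$. By induction, $\nu(e'y)=v(y)+O(p^{-n})$ for all column vectors $y$.

Both $\tau$ and $\gamma$ act linearly and unipotently on the reduction of this lattice. Fix $k$ with $p^{k-2}\ge\dim V$. Then for $\sigma\in\Sigma_k$ we have $\sigma e'=e'u_\sigma$, where $u_\sigma$ has entries in $L_n$ and $v(u_\sigma-1)\ge c_0p^{-n}$.

Take $t\in V\setminus V'$, and $w\in V'_{\overline L}$ maximizing $d=\nu(t-w)$. Then $\nu(\sigma w-w)\ge d$ for all $\sigma\in G_L$. Let $w$ be defined over a finite extension $L'/L_\infty$. By (F3) there is $\theta\in L'$ of trace $1$ with $v(\theta)\ge-p^{-n}$. Write $\mathrm{Tr}(\theta w)=e'y$, with $y$ over $L_\infty$. Then $\nu(t-e'y)\ge d-p^{-n}$, so
$$v(u_\sigma\sigma y-y)\ge d-O(p^{-n})\qquad(\sigma\in\Sigma_k).$$

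Put $m=n+j$, where $j$ is independent of $n$ and $2p^k\mu_m<c_0p^{-n}$. The displayed inequality also holds for $y'=y-P_my$, because $P_m$ is $L_n$-linear. Now
$$u_\sigma\sigma y'-y'=(\sigma y'-y')+(u_\sigma-1)\sigma y'.$$
If $y'\ne0$, Lemma 3.1 gives $\sigma$ for which the first term has valuation at most $v(y')+2p^k\mu_m$. The second term has strictly larger valuation. Hence $v(y')\ge d-O(p^{-n})$.

So $t'=t-e'P_my\in V_{L_m}$ has $\nu(t')\ge d-O(p^{-n})$. Choose $\alpha\in L_m$ with $\alpha t'\in\Lambda$ and $v(\alpha)\le-d+O(p^{-n})$. The image of $\Lambda$ in $(V/V')_{\overline L}$ is $\{\beta t:v(\beta)\ge-d\}$. Therefore the span of $e'$ and $\alpha t'$ contains $p^{O(p^{-m})}\Lambda$. ∎

Now take $v(x)=0$. Let $R=\mathbb Z_p\langle x,1/xP\rangle$ for a monic polynomial $P$, and $R_l=R[\zeta_l,x^{1/p^l}]$.

**Lemma 3.3.** *Let $W$ be finite étale over $\mathrm{Sp}\,R[1/p]$, and put $W_l=W\otimes_RR_l$. For $l\gg0$, every section of $\mathcal O^+/p$ on $W_{\text{ét}}$ is congruent modulo $p^{1/2}$, on $W_l$, to an element of $\mathcal O^+(W_l)$.*

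*Proof.* Choose $\epsilon\in Q_\infty$ with $0<v(\epsilon)<1/8$. By (F3) there are $k$ with $\epsilon\in Q_k$, and finitely many $a_i,b_i\in\mathcal O^+(W_k)$, such that $\sum a_i\otimes b_i$ is congruent modulo $p$ to $\epsilon$ times the diagonal idempotent of $W_k$ over $R_k[1/p]$. Every section $\bar f$ then satisfies $\epsilon\bar f=\sum a_i\mathrm{Tr}(b_i\bar f)$.

Each trace $\bar g=\mathrm{Tr}(b_i\bar f)$ is a section of $\mathcal O^+/p$ on $\mathrm{Sp}\,R_k[1/p]$. On the perfectoid tower, the sections of $\mathcal O^+/p$ are almost equal to $R_\infty/p$ [Sc13, Lemma 4.10]. So $\epsilon\bar g$ is represented by some $g\in R_\infty$ with $v(\sigma g-g)\ge1$ for $\sigma\in\Sigma_k$. Lemma 3.1 gives $v(g-P_lg)\ge1-O(p^{-l})$, uniformly in $g$. Substitute $P_lg$ for $g$ and divide by $\epsilon^2$. ∎

## 4. Curves and bundles over $\overline{\mathbb Q}_p$

**Proposition 4.1.** *Let $C$ be a smooth projective curve over $\overline{\mathbb Q}_p$ and $E$ a semistable bundle of degree $0$ on $C$. Then $E_K$ has a flat frame.*

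### Step 1. Charts

Descend $C$ and $E$ to a finite extension $F\ni\sqrt p$ of $\mathbb Q_p$. Enlarging $F$, we may assume:

* the cyclotomic tower $F=F_0\subset F_1\subset\cdots$ is totally ramified, with $[F_n:F]=p^n$ and $\zeta_n\in F_n$;
* $C$ has a regular strictly semistable model $\mathcal C$.

Let $\pi_n$ be a uniformizer of $F_n$. Fix a finite morphism $w:\mathcal C\to\mathbb P^1_{\mathcal O_F}$. Twists $(a)$ refer to the pullback of $\mathcal O(1)$.

A *chart* is an affine formal open $U=\mathrm{Spf}\,R$ of $\mathcal C$ with $\mathrm{Pic}(R/\pi_0)=0$, together with an étale map to $A_0=\mathcal O_F[x,y]/(xy-\pi_0)$ with $x\in F(C)$. Charts cover $\mathcal C$, since affine curves over finite fields have finite Picard groups. Put
$$A_n=\mathcal O_{F_n}[x_n,y_n]/(x_ny_n-\pi_n),\qquad x=x_n^{p^n},\quad y=(\pi_0/\pi_n^{p^n})y_n^{p^n},$$
and $R_n=R\otimes_{A_0}A_n$.

The ring $R_n$ is regular of dimension two. Its generic fibre $U^{(n)}$ is a Galois cover of that of $U$. The Galois group is a $p$-group acting trivially on $R_n/\pi_n$. The map $A_0/\pi_0\to A_n/\pi_n$ is isomorphic to a power of Frobenius, so $R_n/\pi_n\cong R/\pi_0$. This ring is reduced and one-dimensional with trivial Picard group. Hence projective $R_n$-modules of constant rank are free.

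Start with a finite cover by charts. Choose a dense open $U_0$ in the smooth locus of the special fibre, so small that:

* each component of $U_0$ lies in every chart that meets it;
* each component has a chart coordinate making it finite étale over an open of $\widehat{\mathbb G}_{m,\mathcal O_F}$ defined over $\mathbb Z_p$;
* $w$ is a unit on $U_0$, and no chart coordinate has a zero or pole on its generic fibre.

For each of the finitely many closed points outside $U_0$, take its union with the adjacent components of $U_0$. This gives charts $U_1,U_2,\dots$ with $U_i\cap U_j\subset U_0$ for $i\ne j$. We treat $U_0$ componentwise as a chart.

### Step 2. Lattices and frames

Fix an integer $d\ge1$, to be chosen last. There is a finite Galois-stable spanning set $\mathcal S\subset E\otimes\overline{F(C)}$ such that, on a finite cover of $C$,
$$\text{each } s\in\mathcal S\text{ is regular where }w\ne\infty,\text{ and }w^{-1/d}s\text{ is regular where }w=\infty.\tag{1}$$

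Indeed, let $\mathcal M$ be the tautological line subbundle on the bundle of lines in $E$. By semistability, $\mathcal M^{-1}$ is nef with top self-intersection $0$. Adding $\eta\in\mathbb Q_{>0}$ times a fibre makes it ample. A general complete intersection curve $\Sigma$ for a multiple of this class lies in no prescribed proper subbundle, and
$$\deg\mathcal M|_\Sigma=-(r-1)\eta\deg(\Sigma/C).$$
For small $\eta$, some power of $\mathcal M^d(1)|_\Sigma$ therefore has a nonzero section. Extracting a root gives a vector $s$ as in (1). Repeat until the vectors span, and add all conjugates.

At each valuation of $\overline{F(C)}$ above a generic point $\xi$ of the special fibre, let $\Lambda$ be the lattice spanned by $\mathcal S$. For a chart $U_i$, let $\mathcal N_n$ be the module of sections of $E$ on $U_i^{(n)}$ that lie in $\Lambda$ at all these valuations centred on $U_i$. It is a Galois-stable reflexive $R_n$-module, hence projective, hence free. Choose a basis $e_i^n$.

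The field $\mathcal H(\xi)$ is finite over a field $L$ as in §3. Apply Lemma 3.2 to $E\otimes\mathcal H(\xi)$, viewed over $L$, with the lattice induced from $\Lambda$, and project to one factor. We obtain integers $c,n_0$, **independent of $d$ and $\mathcal S$**, such that
$$\pi_n^c\Lambda\subset\langle e_i^n\rangle\subset\Lambda\qquad(n\ge n_0).\tag{2}$$

Fix $k$, and put $\varpi=\pi_k^c$ and $\delta=v(\varpi)$. In the rest of this section, the constants in $O(\delta)$ and $O(1)$ depend only on $r$. Only finitely many occur, and we take $k$ so large that every $O(\delta)$ is less than $1/4$. We use the following notation.

* A matrix is *tame* if it and its inverse have valuation at least $-O(\delta)$.
* $M\approx M'$ means $v(M-M')\ge\frac12-O(\delta)$.
* For $n\ge k$, $M^{[n]}$ is obtained by raising every entry of $M$ to the power $p^{n-k}$.

On matrices of valuation at least $-O(\delta)p^{k-n}$, the operation $[n]$ commutes up to $\approx$ with products and determinants, because Frobenius is additive modulo $p$.

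Let $B=1/v(\pi_k)$, so that $v(\pi_n^B)=p^{k-n}$. Choose $l\ge k$ with $p^l\ge rB$. A Galois automorphism $\sigma$ acts linearly, with $p$-power order, on each $\pi_n^j\mathcal N_n/\pi_n^{j+1}\mathcal N_n$. This module is free of rank $r$ over a reduced $\mathbb F_p$-algebra, so $(\sigma-1)^r$ kills it. On $\mathcal N_n/\pi_n^B$, which is killed by $p$, we get $\sigma^{p^l}-1=(\sigma-1)^{p^l}=0$. Such $p^l$-th powers generate $\mathrm{Gal}(U_i^{(\infty)}/U_i^{(l)})$. So for $\sigma$ in this group,
$$\sigma e_i^n=e_i^nu_\sigma,\qquad v(u_\sigma-1)\ge p^{k-n}.\tag{3}$$

### Step 3. The Frobenius twists live on a fixed curve

Let $Y^l$ be the cover of $C$ obtained by adjoining $F_l$ and the $p^l$-th roots of all chart coordinates. A *lift* of a geometric point of $Y^l$ above $U_i$ means a lift to $U_i^{(\infty)}$ of its image in $U_i^{(l)}$.

For a point above $U_i\cap U_j$, possibly with $i=j$, and two lifts, write $e_j^n=e_i^ng_{ij}^n$. By (2) and the maximum principle,
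$$v\big((g_{ij}^n)^{\pm1}\big)\ge-\delta p^{k-n}.$$
By (3), $\varpi(g_{ij}^n)^{[n]}$ modulo $p$ does not depend on the lifts. Its entries are thus étale sections of $\mathcal O^+/p$.

Lemma 3.3 gives $l'\ge l$, independent of $n,d,\mathcal S$, with the following property. Put $Y=Y^{l'}$ and let $Y_i$ be the affinoid above $U_i$. Then there are tame matrices $h^n_{0j}$ on $Y_0\cap Y_j$ with $h^n_{0j}\approx(g_{0j}^n)^{[n]}$. Put $h^n_{ii}=1$ and $h_{ij}^n=(h^n_{0i})^{-1}h^n_{0j}$ for $i\neq j$. This is a cocycle, and for all lifts
$$h_{ij}^n\approx(g_{ij}^n)^{[n]}.\tag{4}$$
It defines a vector bundle $E_n$ on $Y$.

From now on assume $n\ge\max(n_0,l')$ and $p^n\le d$. Let $Z\to Y$ be a finite cover over which $Y^n$, $w^{1/d}$ and $\mathcal S$ are defined. Let $\mathcal Y$ and $\mathcal Z$ be the normalizations of $\mathcal C$ in $Y$ and $Z$. Extending the constants of $Z$, we may assume that $\mathcal Z$ has reduced special fibre.

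By (4), the line bundle $\det E_n\otimes(\det E)^{-p^{n-k}}$ on $Z$ has a model on $\mathcal Z$ with trivial reduction. Hence $\deg E_n=0$.

For $s\in\mathcal S$ write $s=e_i^ns_i$ on $Z$ and put $t_i=s_i^{[n]}$. By (1), (2), the maximum principle and $p^{n-k}\le d$,
$$t_i\text{ is a section of }\mathcal O(1)^r\text{ above }U_i,\qquad v(t_i)\ge-\delta,\qquad t_i\approx h_{ij}^nt_j.\tag{5}$$
At each generic point of the special fibre of $\mathcal Z$, some $r$ elements of $\mathcal S$ form a basis of $\Lambda$. By (2), the corresponding vectors $t_0$ form a tame matrix there.

### Step 4. Boundedness

Put $\mathcal O'=\mathcal O_{F_{l'}}$, and write $w:\mathcal Y\to\mathbb P^1_{\mathcal O'}$ for the induced finite flat map. Let $\mathcal E_n$ be the coherent sheaf on $\mathcal Y$ of sections of $E_n$ whose coordinates on $Y_0$ are integral. In each trivialization it lies between $\varpi^{O(1)}\mathcal O^r$ and $\varpi^{-O(1)}\mathcal O^r$. Its special fibre has no sections supported at closed points, so $\mathcal F_n=w_*\mathcal E_n$ is a vector bundle.

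Let $\omega=w^!\mathcal O(-2)$. Choose a map $\omega\to\mathcal O_{\mathcal Y}(a_0)$ that is an isomorphism at the generic points of the special fibre. It is injective modulo $\sqrt p$. Put $a=a_0+2$.

**Claim.** *$\varpi^{O(1)}$ kills $H^1(\mathcal F_n(a))$.*

By duality over $\mathcal O'/\sqrt p$, the dual of $H^1(\mathcal F_n(a))/\sqrt p$ is
$$\mathrm{Hom}(\mathcal E_n(a),\omega/\sqrt p)\subset\mathrm{Hom}(\mathcal E_n,\mathcal O_{\mathcal Y}(-2)/\sqrt p).$$
An element $\lambda$ of the right side is given by row vectors $\lambda_i$ with entries in $\mathcal O(-2)$, such that $v(\lambda_i)\ge-O(\delta)$ and $\lambda_j\approx\lambda_ih^n_{ij}$.

By (5), the products $\varpi^{O(1)}\lambda_it_i$ glue to a section of $\mathcal O_{\mathcal Z}(-1)/\sqrt p$. This section vanishes, because the special fibre of $\mathcal Z$ is reduced and $\mathcal O(1)$ is ample. So $\lambda_0t_0\approx0$ for every $s\in\mathcal S$. The last sentence of Step 3 gives $\lambda_0\approx0$. Thus $\varpi^{O(1)}\lambda$ vanishes above $U_0$, and hence everywhere.

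So $\varpi^{O(1)}$ kills $H^1(\mathcal F_n(a))/\sqrt p$. Since $O(\delta)<1/2$, Nakayama's lemma proves the claim.

By the resolution of the diagonal of $\mathbb P^1$, the cokernel of $H^0(\mathcal F_n(a+1))\otimes\mathcal O\to\mathcal F_n(a+1)$ embeds in $H^1(\mathcal F_n(a))\otimes\mathcal O(-1)$. Moreover $H^0(\mathcal F_n(a+1))$ is free of rank $N=r\chi(\mathcal O_Y(a+1))$, because $\deg E_n=0$. A basis gives a map
$$\Phi^n:\mathcal O_{\mathcal Y}(-a-1)^N\to\mathcal E_n$$
whose cokernel is killed by $\varpi^{O(1)}$. Its image is an $\mathcal O'$-flat quotient with fixed Hilbert polynomial. It defines an $\mathcal O'$-point of a projective Quot scheme $Q$ that is **independent of $n$, $d$ and $\mathcal S$**.

### Step 5. Periodicity

The set $Q(\mathcal O'/\sqrt p)$ is finite. Choose $d$ so large that the number of admissible $n$ exceeds its size. Then for some admissible $n<n'$ the two quotients agree modulo $\sqrt p$.

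On $Y_i$ the matrix $\Phi_i^n$ has a right inverse $\Psi^n_i$, and both have valuation at least $-O(\delta)$. The columns of $1-\Psi_i^n\Phi_i^n$ lie in $\ker\Phi_i^n$. So the agreement of the quotients shows that $A_i'=\Phi_i^{n'}\Psi^n_i$ satisfies $A_i'\Phi_i^n\approx\Phi_i^{n'}$. Exchanging $n$ and $n'$ shows that $A'_i$ is tame. Since $\Phi_i^n=h^n_{ij}\Phi^n_j$, and likewise for $n'$, we get $A_i'h_{ij}^n\approx h_{ij}^{n'}A_j'$.

Write $e_i^{n'}=e_i^nB_i$. By (2), $v(B_i^{\pm1})\ge-\delta p^{k-n}$. Put $g_{ij}=g_{ij}^{n'}=B_i^{-1}g_{ij}^nB_j$ and $A_i=A_i'B_i^{[n]}$. Then $A_i$ is tame, and by (4), for all lifts,
$$A_i\,g_{ij}^{[n]}\approx g_{ij}^{[n']}A_j.\tag{6}$$

### Step 6. Solving the Frobenius equation

Extend scalars to $K$ and take a connected component of $Y$. Choose affinoid perfectoid pro-finite-étale covers of the $Y_i$ on which lifts are defined. Let $\varphi$ be Frobenius on the tilts. Recall that $\sharp$ is multiplicative and valuation preserving, and that on integral elements it is additive and locally surjective modulo $p$.

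Choose matrices $\mathbf A_i$ and $\mathbf g_{ij}$ over the tilts whose sharps approximate $A_i$ and $g_{ij}$ to relative precision $p$. Put $G_{ij}=\varphi^{n-k}(\mathbf g_{ij})$, $\phi=\varphi^{n'-n}$ and $q=p^{n'-n}$. Then (6) reads
$$\mathbf A_iG_{ij}\approx\phi(G_{ij})\mathbf A_j .$$

The Lang map is finite étale and surjective. After finite étale covers we can therefore solve $\phi(X_i)=\mathbf A_iX_i$ with $X_i$ invertible. We have $q\,v(X_i)\ge v(\mathbf A_i)+v(X_i)$, and similarly for the inverse. So $X_i$ and $\phi(X_i)$ are tame, with constants independent of $q$.

For $M_{ij}=X_i^{-1}G_{ij}X_j$ we obtain
$$\phi(M_{ij})-M_{ij}=\phi(X_i)^{-1}\big(\phi(G_{ij})\mathbf A_j-\mathbf A_iG_{ij}\big)X_j\approx0 .$$
Hence $M_{ij}$ differs from a locally constant matrix over $\mathbb F_q$ by a matrix of valuation at least $1/4$.

Apply $\varphi^{k-n}$ and untilt. The frames $f_i=e_i^{n'}\,(\varphi^{k-n}X_i)^\sharp$ of $E$ have transition matrices congruent modulo $p^\epsilon$, where $\epsilon=p^{k-n}/4$, to Teichmüller lifts of locally constant matrices over $\mathbb F_q$. These matrices form a $GL_r(\mathbb F_q)$-cocycle, which is a coboundary on $\widetilde Y$. After modifying the $f_i$ accordingly, Lemma 2.1 gives a flat frame on $Y$. It descends to $C$ by Lemma 2.2. ∎

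## 5. Bundles over $\mathbb C_p$

**Proposition 5.1.** *Let $C$ be a smooth projective curve over $\overline{\mathbb Q}_p$. Every semistable bundle $E$ of degree $0$ on $C_K$ has a flat frame.*

*Proof.* By Lemma 2.2 assume $E$ stable. Spread it out over a $\overline{\mathbb Q}_p$-variety and approximate the corresponding $K$-point by algebraic points. We get stable bundles $E_\nu$ of degree $0$ over $\overline{\mathbb Q}_p$ whose cocycles $g^\nu$, on a fixed finite affinoid cover, converge to a cocycle $g$ for $E$.

Fix a line bundle $A$ of degree greater than twice the genus. For $m\ge1$ and any tensor construction $\mathcal T$, the bundle $\mathcal T(E)\otimes A^m$ is globally generated and has no $H^1$. So its sections $\phi$ deform, linearly in $\phi$, to sections $\phi_\nu\to\phi$ of $\mathcal T(E_\nu)\otimes A^m$.

By Proposition 4.1, $E_\nu$ has a flat frame, which we choose with monodromy in $GL_r(\mathfrak o)$. Let $u_\nu$ denote its matrices in the given trivializations. Fix a disc $D$ in one member of the cover, with Gauss point $\xi$, and trivialize $A$ on it. At a geometric point above $\xi$, the columns of $u_\nu$ span a Galois-stable lattice $\Lambda_\nu$, independent of the lift to $\widetilde C$. Let $\lambda_1\ge\dots\ge\lambda_r$ be the absolute values of its elementary divisors.

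**Bounded case.** Suppose $\lambda_1/\lambda_r$ is bounded on a subsequence. Pair the flat frame and its dual with generators of $E_\nu^\vee\otimes A$ and $E_\nu\otimes A$. Lemma 2.4 gives $|u_\nu|\le c\lambda_1$ and $|u_\nu^{-1}|\le c/\lambda_r$ everywhere. The same matrices define local frames of $E$ on $\widetilde C$, with transition matrices $1+u_\nu^{-1}(g-g^\nu)u_\nu$. These tend to $1$, so Lemma 2.1 applies.

**Unbounded case.** Otherwise $\eta=\lambda_{j+1}/\lambda_j\to0$ on a subsequence, for some $0<j<r$. We derive a contradiction. Scale so that $\lambda_1\cdots\lambda_j=1$. Then $\bigwedge^j\Lambda_\nu$ contains a decomposable vector $w$ of norm $1$, with one coordinate equal to $1$, such that every vector of the lattice is within $\eta$ of a multiple of $w$. In particular $|\sigma w-w|\le\eta$ for all Galois automorphisms $\sigma$.

Apply (F4), approximate by rational functions and clear denominators. We get a vector $\ell=\ell_\nu$ of polynomials in $z$, of Gauss norm $1$, such that by the maximum principle:

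* $\ell$ satisfies the Plücker equations up to $O(\eta)$ on $D$;
* $|\ell\wedge\omega|=O(\eta)$ and $|\omega|\le1$ above $D$, for each column $\omega$ of $\bigwedge^ju_\nu$.

Choose $\omega$ of norm $1$ at some point above $\xi$. Choose $a=a_\nu\in\mathfrak o$ such that a coordinate of $\ell(a)$ is a unit. Above $\xi$ and above $\{|z-a|<1\}$ we then have $\omega=t\ell+O(\eta)$ with $|t|\le1$. Moreover $|t|=1$ at some point above $\xi$.

Let $\mathbb P$ be the bundle of lines in $\bigwedge^jE$. Its $\mathcal O(1)$ is nef, so $\mathcal L=\mathcal O(1)\otimes A$ is ample. Fix $m$, a norm on $H^0(\mathbb P,\mathcal L^m)$, and $k=m\deg A+1$. Let $\phi$ have norm at most $1$, and suppose that $\phi_\nu(\ell)$ vanishes to order greater than $k$ at $a$. Put $M=\sup_D|\phi_\nu(\ell)|$. Lemma 2.4, applied to $\phi_\nu(\omega)$, gives for $\varepsilon<1$
$$M\le c\,\varepsilon^{-k}\big(\varepsilon^{k+1}M+O(\eta)\big)+O(\eta).$$
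Fixing $\varepsilon$ with $c\varepsilon<1$, we find $M=O(\eta)$. This holds on the unit ball of a subspace of codimension at most $k+1$.

Pass to a nonprincipal ultralimit in $\nu$. For $b\in\mathfrak m$, the points $[\ell_\nu(a_\nu+b)]$ have limits $P_b\in\mathbb P(K^*)$. They lie in the Grassmann bundle, over distinct points of $C$. Taking limits of orthonormal bases of the subspaces above, we find a subspace of $H^0(\mathbb P_{K^*},\mathcal L^m)$ of codimension at most $m\deg A+2$ that vanishes at every $P_b$.

Let $\Sigma$ be an integral curve dominating $C$ in the Zariski closure of the $P_b$. For large $m$ we get $h^0(\Sigma,\mathcal L^m)\le m\deg A+2$. Hence
$$\deg\mathcal O(1)|_\Sigma+\deg(\Sigma/C)\deg A\le\deg A.$$
So $\Sigma$ is a section on which $\mathcal O(1)$ has degree $0$. It gives a subbundle of $E_{K^*}$ of rank $j$ and degree $0$, contradicting stability. ∎

## 6. Higher dimension

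Let $E$ be numerically flat and $\dim X\ge2$. By Chow's lemma, resolution of singularities and Lemma 2.2, assume $X$ projective. Embed it by a high Veronese embedding, so that smooth linear curve sections have genus $g\ge2$ with $2g>b_1(X)$.

Over $\mathbb C$, a numerically flat bundle $\mathcal F$ is an iterated extension of unitary flat bundles [DPS, Thm. 1.18]. By Kodaira–Nakano vanishing and the Lefschetz principle,
$$H^i(X_K,\mathcal F(-j))=0\qquad(i<\dim X,\ j>0).\tag{7}$$
By duality and Castelnuovo–Mumford regularity, $\mathcal F\otimes A$ is globally generated, where $A=\omega_X(\dim X+1)$ does not depend on $\mathcal F$.

Choose a Lefschetz pencil on a smooth linear surface section of $X$, a base point $x$ of the pencil, and a frame of $E$ near $x$. Let $\mathcal C\to T$ be the family of all smooth linear curve sections through $x$. The variety $T$ is open in a Grassmannian. For $t\in T(\overline{\mathbb Q}_p)$, Proposition 5.1 gives a flat frame $e_t$ on $C_t$. Normalize it to equal the chosen frame at a point $\tilde x$ above $x$, and let $G_t\subset GL_r(K)$ be its monodromy group.

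Call $t$ *good* if, for every $N$, the set of $t'$ with $G_{t'}H_N=G_tH_N$ is Zariski dense. There are only countably many finite unions of $H_N$-cosets. So the other points lie in countably many proper subvarieties. By Baire's theorem over each finite extension of $\mathbb Q_p$, the good points are dense in $T(K)$, hence in $T_K^{\rm an}$.

**Proposition 6.1.** *The group $\Gamma$ generated by the $G_t$, for all good $t$, is compact.*

*Proof.* Let $\mathcal R_d$ be the space of $A$-valued functions of fibre degree at most $d$ on the total space of $\mathcal Hom(\mathcal O^r,E)$. Let $\mathrm{Pol}_d$ be the space of polynomials of degree at most $d$ on $M_r(K)$. Trivialize $A$ near $x$. By global generation, evaluation at $x$ maps $\mathcal R_d$ onto $\mathrm{Pol}_d$.

Below, $s\in\mathcal R_d$, and $\Omega$ is a finite union of cosets $gH_N$. Its stabilizer under left multiplication is open. The sign $\ll$ allows constants independent of $s$ **and of $d$**.

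*Estimates on one curve.* Expand $s=\sum s_iz^i$ along $C_t$ at $x$, with $s_i\in\mathrm{Pol}_d$. Put
$$\|s\|_{t,k,\Omega}=\max_{i\le k}\sup_\Omega|s_i|,\qquad S_{t,\Omega}(s)=\sup_{m\in\Omega}\ \sup_{\widetilde C_t}|s(e_tm)|.$$
Deck transformations show that $S_{t,g\Omega}=S_{t,\Omega}$ for $g\in G_t$.

Near $\tilde x$, the matrix of $e_t$ stabilizes $\Omega$. Since $\widetilde C_t\to C_t^{\rm an}$ is open, every $K$-point of a small disc around $x$ has a lift with this property. Rescale $z$ so that this is the unit disc. Cauchy's inequality gives, for every $k$,
$$\|s\|_{t,k,\Omega}\le\max_i\sup_\Omega|s_i|\ll S_{t,\Omega}(s).\tag{8}$$

If $G_t\Omega=\Omega$, all lifts of these points have the property. With $k_0=\deg A|_{C_t}+1$, Lemma 2.4 and (8) then give
$$S_{t,\Omega}(s)\le c\,\varepsilon^{-k_0}\max\big(\|s\|_{t,k_0,\Omega},\ \varepsilon^{k_0+1}S_{t,\Omega}(s)\big).$$
Taking $\varepsilon$ small yields
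$$S_{t,\Omega}(s)\ll\|s\|_{t,k',\Omega}\tag{9}$$
with $k'=k_0$. For general $\Omega$, apply the same argument on the finite étale cover of $C_t$ defined by the stabilizer of $\Omega$. This gives (9) for some $k'$.

*Comparing curves.* Let $J_k$ be the quotient of $\mathcal O_{X_K,x}$ by the functions vanishing to order greater than $k$ along every $C_t$. It is finite-dimensional. Fix a basis, and let $\|s\|_{k,\Omega}$ be the supremum on $\Omega$ of the coordinates of $s$ in $\mathrm{Pol}_d\otimes J_k$. Then $\|s\|_{t,k,\Omega}\ll\|s\|_{k,\Omega}$ for each $t$.

Vanishing of a jet along $C_t$ is a closed condition on $t$. So any Zariski dense set of parameters contains finitely many $t_i$ with $\|s\|_{k,\Omega}\ll\max_i\|s\|_{t_i,k,\Omega}$.

Suppose $g$ belongs to the monodromy group of a good point. For a Zariski dense set of $t$ there is then $g_t\in G_t$ with $g_t\Omega=g\Omega$. By (8) and (9), for every $k$ there is $k'$ with $\|s\|_{k,g\Omega}\ll\|s\|_{k',\Omega}$. By iteration this holds for all $g\in\Gamma$.

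Fix a good point with group $G$, and take $\Omega=GH_N$. Then $G_t\Omega=\Omega$ for a Zariski dense set of $t$. So (8) and (9) give $\|s\|_{k',\Omega}\ll\|s\|_{k_0,\Omega}$. Altogether,
$$\|s\|_{k_0,g\Omega}\ll\|s\|_{k_0,\Omega}\qquad(g\in\Gamma).\tag{10}$$

*Counting.* Let $g_1G,\dots,g_nG$ be distinct cosets in $\Gamma$. Polynomials are uniformly dense in the continuous functions on a compact subset of $M_r(K)$ [Ka]. So there are polynomials $\epsilon_i$ with $|\epsilon_i|=1$ on $g_iG$ and $|\epsilon_i|\le|p|$ on $g_jG$ for $j\ne i$. Choose $N$ so large that these bounds persist on the sets $g_j\Omega$.

Let $V_d$ be the image of $\mathcal R_d$ in $\mathrm{Pol}_d\otimes J_{k_0}$. Then $\dim V_d\ge\dim\mathrm{Pol}_d$. For a large $q$ independent of $d$, and $b=q\max\deg\epsilon_i$, consider
$$V_d^n\to\mathrm{Pol}_{d+b}\otimes J_{k_0},\qquad(F_i)\mapsto\sum_i\epsilon_i^q\,(F_i\circ g_i^{-1}).$$
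This map is injective. Indeed, choose $i$ with $\sup_\Omega|F_i|$ maximal and nonzero. By (10), the $i$-th term has strictly larger supremum on $g_i\Omega$ than the others.

Letting $d\to\infty$ gives $n\le\dim J_{k_0}$. Thus the compact group $G$ has finite index in $\Gamma$. ∎

Change the frame at $x$ so that $\Gamma\subset GL_r(\mathfrak o)$. Let $\Pi$ be the fundamental group, based at $x$, of a smooth member of the pencil. The section $x$ gives $\pi_1(\mathcal C)=\Pi\rtimes\pi_1(T)$. A point $\tau$ of the universal cover of $T$ above a good $t$ identifies $\Pi$ with $\pi_1(C_t,x)$. It thus defines a monodromy representation $\rho_\tau:\Pi\to\Gamma$.

**Proposition 6.2.** *The representation $\rho_\tau$ does not depend on $\tau$.*

*Proof.* Fix $N>c_r$ and put $N'=N-c_r$. There are finitely many continuous homomorphisms $\bar\rho:\Pi\to\Gamma/(\Gamma\cap H_N)$. The intersection $\Pi'$ of their kernels is open and characteristic. Over a connected finite étale cover $T'\to T$, it defines a $\Pi/\Pi'$-cover $\mathcal C'\to\mathcal C_{T'}$. This has sections $y_\gamma$ above $x$, indexed by $\gamma\in\Pi/\Pi'$.

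Let $Z_{\bar\rho}$ be the set of good points of $T'$ whose monodromy reduces to $\bar\rho$. The closures of these finitely many sets cover the connected space $T_K'^{\rm an}$. It suffices to show that if two closures meet, the two homomorphisms agree modulo $p^{N'/2}$. Then all $\rho_\tau$ agree modulo $p^{N'/2}$, for every $N$.

On $Z_{\bar\rho}$, the value of the flat frame above $y_\gamma$ is congruent modulo $p^N$ to a fixed matrix $\beta_\gamma\in\Gamma$, with $\beta_1=1$. These matrices determine $\bar\rho$. By Lemma 2.3, each $t\in Z_{\bar\rho}$ has the following property:

$(*)$ $E$ extends to a bundle $\mathcal E$ on the stable model of $C'_t$, with a trivialization modulo $p^{N'}$, such that each $\beta_\gamma$ is a basis of $y_\gamma^*\mathcal E$ reducing to this trivialization.

We claim that $(*)$ holds at each point $t$ of the closure, over a field extension. Choose an ultrafilter on $Z_{\bar\rho}$ converging to $t$. It gives an $\mathfrak O[1/p]$-point of $T'$ whose reduction $t^*\in T'(K^*)$ lies above $t$.

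Stable curves of fixed genus, with bundles of rank $r$ having trivial special fibre, sections, and bases along the sections, are parametrized by a scheme of finite type. (Use the tricanonical embedding and a Quot scheme.) Trivializations are parametrized by an Isom scheme of finite type over it. So the data in $(*)$ have an ultraproduct over $\mathfrak O$.

Over $\mathrm{Frac}\,\mathfrak O$, the resulting pointed curve and framed bundle are isomorphic to the pullback of $(\mathcal C',y_\gamma,E,\beta_\gamma)$. The isomorphism of curves extends over $\mathfrak O[1/p]$, because the stack of stable curves is separated.

Multiply the isomorphism of bundles by a scalar $\lambda$ so that it extends over $\mathfrak O[1/p]$ with nonzero reduction. This reduction is a map between semistable bundles of degree $0$, by Lemmas 2.1 and 2.2, so it has constant rank. At $y_1$ it is $\lambda$ times the identity. Hence $\lambda$ is a unit, and the framed isomorphism extends. This proves $(*)$ at $t^*$.

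By Lemma 2.1, $E$ has a flat frame on $C'_{t^*}$ congruent to $\beta_\gamma$ modulo $p^{N'/2}$ above each $y_\gamma$. If $t$ lies in two closures, compare the two flat frames over a common field extension. They differ by a constant matrix, which is congruent to $1$ because $\beta_1=1$ for both. So the two families $(\beta_\gamma)$ are congruent modulo $p^{N'/2}$. ∎

**End of the proof of Theorem 1.** The common representation $\rho$ is invariant under $\pi_1(T)$. Identify $\overline{\mathbb Q}_p$ with $\mathbb C$. By Lefschetz theory, $\Pi\to\pi_1(X)$ is surjective, and its kernel is topologically normally generated by the vanishing cycles of the pencil.

The homology classes of the vanishing cycles are conjugate up to sign. They span the kernel of $H_1(C_t,\mathbb Q)\to H_1(X,\mathbb Q)$, which is nonzero since $2g>b_1(X)$. So every vanishing cycle $\alpha$ is nonseparating.

The Dehn twist about $\alpha$ is induced by an element of $\pi_1(T)$. It multiplies a loop crossing $\alpha$ once by a conjugate of $\alpha^{\pm1}$. Invariance therefore gives $\rho(\alpha)=1$, and $\rho$ factors through $\pi_1(X)$.

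Let $V$ be the pro-étale bundle on $X_K$ attached to $\rho$. For good $t$ we have $V|_{C_t}\cong E|_{C_t}\otimes\widehat{\mathcal O}$. By (F5), the Higgs field of $V$ vanishes along these curves, and by density along all $C_t$. At a general point of $X$, the tangent lines of the $C_t$ span the tangent space, because we use a Veronese embedding. So the Higgs field vanishes.

By (F5) and GAGA, $V=E'\otimes\widehat{\mathcal O}$ for a vector bundle $E'$. It has a flat frame, so it is numerically flat by Lemma 2.2.

Finally, fix a good $t$. By (7) and the Koszul resolution of $\mathcal O_{C_t}$, the isomorphism $E'|_{C_t}\cong E|_{C_t}$ extends to a map $E'\to E$. Its determinant is a nonzero section of a numerically trivial line bundle, so it vanishes nowhere. Thus $E\cong E'$ has a flat frame. ∎
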